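\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title[A Two-Dimensional Displacement Model]{A Two-Dimensional Random Displacement Model Whose Integrated Density of States Is Not H\"older Continuous}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a random displacement model on $\Z^2$, with a periodic background and Bernoulli distributed displacements, whose integrated density of states satisfies
\[
N(\varepsilon)-N(-\varepsilon)\ge \exp\big(-C|\log\varepsilon|^{4/5}\log|\log\varepsilon|\big)
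\]
for all small $\varepsilon$. Thus H\"older continuity, and every Wegner estimate of H\"older type, can fail for a two-dimensional Schr\"odinger operator whose potential is bounded and i.i.d.\ from cell to cell. There are similar examples with any non-degenerate distribution. The cause is a hidden chiral structure at a single energy, which relates the operator to a polymer in a random environment.
\end{abstract}

\maketitle

\section{Introduction}

The integrated density of states (IDS) of every bounded ergodic Schr\"odinger operator on $\Z^d$ is log-H\"older continuous \cite{CS}, and limit-periodic examples show that this cannot be improved \cite{GK}. For random potentials one usually has much more. The IDS of the Anderson model with a bounded single-site density is Lipschitz continuous \cite{Wegner}. Wegner estimates, which bound the probability of finding an eigenvalue in a short interval by a power of its length times a power of the volume, are also known for several models that depend non-monotonically on their random parameters. Examples are discrete alloy-type models with sign-changing single-site potentials \cite{Veselic} and the continuum random displacement model near its spectral minimum \cite{KLNS}.

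In dimension one, independence alone does not give such regularity. Baker, Loss and Stolz \cite{BLS} in the continuum, and Nichols and Stolz \cite{NS} on the lattice, found $1/\log^2$-singularities in the IDS of the Bernoulli displacement model. These are the singularities of Dyson's random chain \cite{Dyson}, see also \cite{KV1,DKS}. They occur because, at special energies, the logarithm of a solution performs an unbiased random walk. This mechanism relies on matching solutions from cell to cell at single points, and it has no evident counterpart for $d\ge2$. The anomalies found in higher dimension, such as the van Hove edges of \cite{KN}, are compatible with H\"older continuity.

Nichols and Stolz remark that a Wegner estimate should not be expected for the multi-dimensional discrete displacement model, since its randomness is discrete. Discrete randomness is now much better understood, and the Anderson-Bernoulli model is known to be localized near its spectral edges in every dimension \cite{DS,LZ,LLZ}. However, as far as we know, it has remained open whether H\"older continuity of the IDS can actually fail in any dimension $d\ge 2$ for a bounded potential that is i.i.d.\ from cell to cell.

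We show that it fails in dimension two, and that it does so for a displacement model. We also find that discreteness is not the reason: there is an example for every non-degenerate distribution of the random parameters, including the uniform one. The singularity which we prove is stronger than any power, but weaker than the power of a logarithm which we expect, see Section~\ref{sec:remarks}.

The starting point is an algebraic identity. We find a family of potentials on $\Z^2$, depending locally on an arbitrary function, for which the Schr\"odinger operator at energy zero contains a hopping operator between the even and the odd sites, with variable coefficients. For a suitable choice of the function, the hopping equation is solved by sums over paths with positive weights. We tune a coupling constant so that these sums neither grow nor decay exponentially. Their fluctuations then take the place of the one-dimensional random walk.

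Several earlier ideas are related. For two-dimensional operators with random \emph{hopping} terms and no potential, singularities at energy zero have long been predicted \cite{Gade,MDH}. Kotowski and Vir\'ag \cite{KV2} expressed the smallest eigenvalues of such an operator on a piece of the hexagonal lattice through directed polymers. The trivial case of our identity, a potential which vanishes on one sublattice, is a trimmed model in the sense of \cite{ES}. The identity is similar in spirit to the factorizations of lattice operators in \cite{ND}. Our fluctuation bound combines a change of measure, as in the logarithmic lower bounds for planar first passage percolation \cite{NP,Chatterjee}, with the fact that a curve of finite length is almost straight at most scales \cite{Jones}. The proofs below do not use results from these papers.

Section~\ref{sec:results} states the results. In Section~\ref{sec:symmetry} we prove the identity and construct the model. The coupling constant is chosen in Section~\ref{sec:critical}, and the fluctuation bound is proven in Section~\ref{sec:large}. Section~\ref{sec:dos} turns it into a bound on the IDS. Section~\ref{sec:remarks} contains remarks and open problems.

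\section{Model and Results}\label{sec:results}

\subsection{Basics}

We write $|\cdot|$ for the $1$-norm on $\Z^2$ and
\[
(h_0u)(m)=-\sum_{|m'-m|=1}u(m'),\qquad u\in\ell^2(\Z^2).
\]
A site $m$ is even or odd according to the parity of $m_1+m_2$. Odd sites are denoted by $f$. We write operators as block matrices with respect to $\ell^2(\Z^2)=\ell^2(\mathrm{even})\oplus\ell^2(\mathrm{odd})$. Let $A:\ell^2(\mathrm{even})\to\ell^2(\mathrm{odd})$ have the entries $A(f,m)=1$ if $|f-m|=1$, and $0$ otherwise.

\subsection{A Hidden Symmetry}

Let $w$ be a real function on the even sites. Every unit square has one even corner on its left side and one on its right side. The \emph{increment} of the square is the value of $w$ at the latter minus its value at the former. We assume:

\begin{quote}
($\mathbf{H}$) All increments lie in a compact subset of $(0,\infty)$.
\end{quote}

For neighbors $f$ and $m$, let $\pi(f,m)$ be the product of the increments of the two squares containing the edge $\{f,m\}$. Let $\pi(f)$ be the product of the increments of the four squares containing $f$. Set
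\begin{equation}\label{eq:LB}
L(f,m)=\frac{\sqrt{\pi(f)}}{\pi(f,m)},\quad
\rho(f,m)=\frac{w(2f-m)-w(m)}{\pi(f,m)},\quad
B(f,m)=\frac{\rho(f,m)}{1+L(f,m)},
\end{equation}
and let all three vanish if $f$ and $m$ are not neighbors. Finally, let
\[
U(f)=w(f+e_1)+w(f-e_1)-w(f+e_2)-w(f-e_2),\qquad R(m)=\sum_f\rho(f,m).
\]
The potential $V[w]$ is defined to be $R$ on the even sites and $-U$ on the odd sites. By ($\mathbf H$), all these functions and operators are bounded.

\begin{theorem}\label{thm:symmetry}
Suppose $(\mathbf H)$ holds. Then
\begin{equation}\label{eq:congruence}
\begin{pmatrix} I&B^*\\0&I\end{pmatrix}\big(h_0+V[w]\big)\begin{pmatrix} I&0\\B&I\end{pmatrix}
=-\begin{pmatrix}0&L^*\\L&U\end{pmatrix},
\end{equation}
and, for every $\psi\in\ell^2(\mathrm{even})$,
\begin{equation}\label{eq:intertwine}
\big(h_0+V[w]\big)\begin{pmatrix}\psi\\B\psi\end{pmatrix}=\begin{pmatrix}B^*L\psi\\-L\psi\end{pmatrix}.
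\end{equation}
\end{theorem}

The vanishing block in (\ref{eq:congruence}) is what we mean by a hidden chiral structure. In general $V[w]$ vanishes on neither sublattice.

\subsection{The Random Displacement Model}

Let $\Lambda=[0,31]^2\subset\Z^2$ and $z=(12,12)$. Let $V_{per}$ be a real $32\Z^2$-periodic potential, and let $q$ be a real single-site potential supported in
\[
\Lambda_0=\{m:|m-(9,9)|\le2\}.
\]
For i.i.d.\ random variables $\omega_k$, $k\in\Z^2$, with $\PP(\omega_k=1)=p$ and $\PP(\omega_k=0)=1-p$, we consider
\begin{equation}\label{eq:RDM}
h_\omega=h_0+V_{per}+\sum_{k\in\Z^2}q(\cdot-32k-\omega_kz).
\end{equation}
Each tile $\Lambda+32k$ thus contains one copy of $q$, in one of two positions. This is the Bernoulli displacement model of \cite{NS} in two dimensions, with a periodic background added as in \cite{GhK}. Its IDS is
\[
N(E)=\frac1{|\Lambda|}\sum_{m\in\Lambda}\E\langle\delta_m,\chi_{(-\infty,E]}(h_\omega)\delta_m\rangle .
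\]

\begin{theorem}\label{thm:main}
For every $p\in(0,1)$ there are $V_{per}$, $q$ and $C<\infty$ such that the IDS of $(\ref{eq:RDM})$ satisfies
\begin{equation}\label{eq:main}
N(\varepsilon)-N(-\varepsilon)\ge\exp\big(-C|\log\varepsilon|^{4/5}\log|\log\varepsilon|\big)
\end{equation}
for all sufficiently small $\varepsilon>0$. In particular, $N$ is not H\"older continuous of any order at $E=0$.
\end{theorem}

\subsection{General Distributions}

Theorem~\ref{thm:main} is the case $\mu=(1-p)\delta_0+p\delta_1$, $q=q_1$, of the following result.

\begin{theorem}\label{thm:general}
Let the $\omega_k$ be i.i.d.\ with a distribution $\mu$ on $[0,1]$ which is not a point mass. There are a $32\Z^2$-periodic potential $V_{per}$ and potentials $q_s$, $s\in[0,1]$, supported in $\Lambda_0$, real analytic in $s$ and with $q_0=0$, such that the IDS of
\begin{equation}\label{eq:general}
h_\omega=h_0+V_{per}+\sum_{k\in\Z^2}\big(q_{1-\omega_k}(\cdot-32k)+q_{\omega_k}(\cdot-32k-z)\big)
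\end{equation}
satisfies $(\ref{eq:main})$.
\end{theorem}

For these operators the usual Wegner estimates fail, and so does the a priori bound of the fractional moment method \cite{AM}. Let $h_\omega^\Gamma$ be the restriction of $h_\omega$ to a square $\Gamma$.

\begin{corollary}\label{cor:wegner}
The operators constructed for Theorems~\ref{thm:main} and \ref{thm:general} have the following properties for every $\tau\in(0,1)$.
\begin{itemize}
\item[(a)] There are no constants $C,\nu$ such that
$\PP\big(\operatorname{dist}(0,\sigma(h^\Gamma_\omega))\le\varepsilon\big)\le C|\Gamma|^\nu\varepsilon^\tau$
for all squares $\Gamma$ and all $\varepsilon>0$.
\item[(b)] $\sup_{\varepsilon>0}\max_{m\in\Lambda}\E|\langle\delta_m,(h_\omega-i\varepsilon)^{-1}\delta_m\rangle|^\tau=\infty$.
\end{itemize}
\end{corollary}

\section{The Hidden Symmetry and Consequences}\label{sec:symmetry}

\subsection{Proof of Theorem~\ref{thm:symmetry}}

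Fix an odd site $f$ and call its neighbors $\mathsf N,\mathsf E,\mathsf S,\mathsf W$. The increments of the four squares at $f$ are
\[
a=w(\mathsf N)-w(\mathsf W),\quad b=w(\mathsf E)-w(\mathsf N),\quad c=w(\mathsf S)-w(\mathsf W),\quad d=w(\mathsf E)-w(\mathsf S),
\]
and $U=U(f)=d-a=b-c$. Writing $L_m=L(f,m)$, and likewise $\rho_m$ and $B_m$, we have
\[
L_{\mathsf W}=L_{\mathsf E}^{-1}=\sqrt{\frac{bd}{ac}},\qquad L_{\mathsf N}=L_{\mathsf S}^{-1}=\sqrt{\frac{cd}{ab}},
\]
\[
\rho_{\mathsf W}=\frac{a+b}{ac},\quad \rho_{\mathsf E}=-\frac{a+b}{bd},\quad \rho_{\mathsf N}=\frac{c-a}{ab},\quad \rho_{\mathsf S}=\frac{a-c}{cd}.
\]
Since $bd-ac=U(a+b)$ and $cd-ab=U(c-a)$, all four neighbors satisfy $L_m^2-1=U\rho_m$. Hence $L_m=1+UB_m$, that is,
\begin{equation}\label{eq:LAUB}
L=A+UB.
\end{equation}

Next we show that
\begin{equation}\label{eq:riccati}
A^*B+B^*A+B^*UB=R.
\end{equation}
The contribution of $f$ to the $(m,m')$ entry of the left side is $B_m+B_{m'}+UB_mB_{m'}$. For $U\neq0$ this equals $(L_mL_{m'}-1)/U$. It is therefore $\rho_m$ if $m=m'$, and $0$ if $m$ and $m'$ are opposite neighbors of $f$. The remaining products are
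\[
L_{\mathsf W}L_{\mathsf N}=\frac da,\qquad L_{\mathsf W}L_{\mathsf S}=\frac bc,\qquad L_{\mathsf E}L_{\mathsf N}=\frac cb,\qquad L_{\mathsf E}L_{\mathsf S}=\frac ad,
\]
and they give the contributions $1/a$, $1/c$, $-1/b$ and $-1/d$. By continuity in $(a,b,c,d)$, these values also hold for $U=0$. Thus, if $m$ and $m'$ are the even corners of a square with increment $e$, then its right odd corner contributes $1/e$ and its left odd corner contributes $-1/e$. These cancel, which proves (\ref{eq:riccati}).

By (\ref{eq:LAUB}) and (\ref{eq:riccati}) we have $R-A^*B=B^*L$. As
\[
h_0+V[w]=\begin{pmatrix}R&-A^*\\-A&-U\end{pmatrix},
\]
both (\ref{eq:intertwine}) and (\ref{eq:congruence}) follow by matrix multiplication. \qed

\subsection{Construction of the Potential}

Fix $\mu$ as in Theorem~\ref{thm:general} and put $\delta=10^{-6}$. Our model has two parameters,
\[
\theta\in\Theta=[\delta/2,\,4/3]\qquad\text{and}\qquad\eta\in(0,\delta].
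\]
For $(i,j)=16k+(i_0,j_0)$ with $k\in\Z^2$ and $0\le i_0,j_0\le15$, let
\[
\alpha_{ij}=\begin{cases}
\theta\,(1+(1-\omega_k)/4)&\text{if }(i_0,j_0)=(4,4),\\
\theta\,(1+\omega_k/4)&\text{if }(i_0,j_0)=(10,10),\\
\eta&\text{if }\max(|i_0-4|,|j_0-4|)=2,\\
\theta&\text{in all other cases with $j$ even},\\
\delta&\text{in all other cases with $j$ odd}.
\end{cases}
\]
Note that
\begin{equation}\label{eq:alpha}
\alpha_{ij}\le5/3\ \text{ for all }j,\qquad\alpha_{ij}\le\delta\ \text{ for odd }j.
\end{equation}
Define $w_\omega(2i,2j)=2i$ and $w_\omega(2i+1,2j+1)=2i+\alpha_{ij}$. The squares with lower left corners $(2i,r)$ and $(2i+1,r)$ then have the increments
\[
\alpha(i,r):=\alpha_{i,\lfloor r/2\rfloor}\qquad\text{and}\qquad\beta(i,r):=2-\alpha(i,r)\ge 1/3,
\]
respectively. So ($\mathbf H$) holds, and we set $h_\omega=h_0+V[w_\omega]$.

This operator has the form (\ref{eq:general}). To see this, let $V_{per}$ be the potential obtained when the two random values of $\alpha$ in each period are replaced by $\theta$. Changing $w$ at one site $m$ affects $U(f)$ and $\rho(f,\cdot)$ only for the four neighbors $f$ of $m$. The resulting change of the potential is supported within distance $2$ of $m$, and it depends only on the differences of $w$ within that distance. The random values sit at the sites $(9,9)+32k$ and $(9,9)+z+32k$. Around all of these sites the differences are the same, because the adjacent values of $\alpha$ are $\theta$ horizontally and $\delta$ vertically. Thus (\ref{eq:general}) holds, with $q_s$ the change caused by raising $w(9,9)$ by $\theta s/4$.

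It remains to choose $\eta$ and $\theta$.

\subsection{Sums over Paths}

We split the lattice into the pairs $\{(2i,r),(2i+1,r)\}$ and index them by the sites $x=(i,r)$ of a second copy of $\Z^2$. We call $x_1=i$ the column and $x_2=r$ the row of $x$. Let $m_x$ be the even and $f_x$ the odd site of the pair.

The neighbors of $f_x$ are $m_x$ and three further sites $m_y$. For these three we call $y\to x$ a \emph{step} and give it the weight $t(y,x)=L(f_x,m_y)/L(f_x,m_x)$. Vertical steps go in both directions. Horizontal steps go to the right in odd rows and to the left in even rows. With $i'=i$ for even $r$ and $i'=i-1$ for odd $r$, (\ref{eq:LB}) gives
\begin{equation}\label{eq:weights}
t(y,x)=\begin{cases}
\dfrac{\alpha(i,r-1)\,\alpha(i,r)}{\beta(i',r-1)\,\beta(i',r)}&\text{for the horizontal step},\\[3mm]
\alpha(i,r-1)/\beta(i',r)&\text{for }y=(i,r+1),\\[1mm]
\alpha(i,r)/\beta(i',r-1)&\text{for }y=(i,r-1).
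\end{cases}
\end{equation}
These formulas also make sense for $\eta=0$. Put $(\mathcal T\varphi)(x)=\sum_yt(y,x)\varphi(y)$.

\begin{lemma}\label{lem:transfer}
For $\eta>0$ there is $C$ with the following property. For every finitely supported $\varphi$ there is $u$, supported within distance one of $\{m_x:\varphi(x)\ne0\}$, such that $\|u\|\ge\|\varphi\|$ and $\|h_\omega u\|\le C\|\varphi-\mathcal T\varphi\|$.
\end{lemma}

\begin{proof}
Let $\psi(m_x)=(-1)^{x_1+x_2}\varphi(x)$. Then $(L\psi)(f_x)=\pm L(f_x,m_x)(\varphi-\mathcal T\varphi)(x)$. Take $u=(\psi,B\psi)$ and apply (\ref{eq:intertwine}).
\end{proof}

A \emph{path} $\gamma$ is a sequence of $|\gamma|\ge0$ consecutive steps, and its weight $t(\gamma)$ is the product of their weights. Paths may intersect themselves. In a rectangle with at least two rows, every site can be reached from every other by a path inside the rectangle.

\begin{lemma}\label{lem:paths}
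Let $C_1=2/\delta$ and $e^\kappa=\delta^{-1/2}$. For all $\theta\in\Theta$, $\eta\in[0,\delta]$, $\omega$, $y\in\Z^2$ and $n\in\Z$,
\begin{equation}\label{eq:paths}
\sum_{\gamma\text{ from }y\text{ to column }y_1+n}e^{|\gamma|}\,t(\gamma)\le C_1e^{\kappa n}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi(i,r)=i-\operatorname{dist}(r,1+4\Z)$. Each step changes $\Phi$ by $\pm1$, and by (\ref{eq:alpha}) each step has weight at most $25$. A step into $(i,r)$ lowers $\Phi$ in three cases: it is horizontal and $r$ is even, it comes from above and $r\equiv0,3\pmod4$, or it comes from below and $r\equiv2,3\pmod4$. In each case the numerator in (\ref{eq:weights}) contains an $\alpha_{ij}$ with odd $j$, so the weight is at most $25\delta$. Hence
\[
t(y,x)\le25\,\delta^{1/2}e^{\kappa(\Phi(x)-\Phi(y))}.
\]
Along each path in (\ref{eq:paths}), $\Phi$ increases by at most $n+2$. There are $3^l$ paths of length $l$ starting at $y$, and $75e\,\delta^{1/2}<1/2$. Summing over $l$ gives the claim.
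\end{proof}

In particular, all sums over paths below converge uniformly, and so they are continuous in $\theta$, $\eta$ and $\omega$.

\subsection{The Choice of $\eta$}

The \emph{cell} with \emph{label} $\omega_k$ is the rectangle $[0,15]\times[0,31]+(16k_1,32k_2)$ in the lattice of pairs. By (\ref{eq:weights}), the label $\omega_k$ affects only steps inside this cell. Choose $s_-<s_+$ such that
\[
p_-=\mu([0,s_-])>0\qquad\text{and}\qquad p_+=\mu([s_+,1])>0.
\]
Labels in $[0,s_-]$ are called \emph{low} and labels in $[s_+,1]$ \emph{high}.

Raising a label increases some weights and decreases others. The purpose of $\eta$ is to make the latter nearly inaccessible. For a rectangle $Q$, let $G_Q(y,x)$ be the total weight of the paths from $y$ to $x$ inside $Q$. A boundary site of $Q$ is a site of $Q$ with a neighbor outside of $Q$.

\begin{lemma}\label{lem:monotone}
There is $\eta\in(0,\delta]$ such that, for every $\theta\in\Theta$ and every rectangle $Q$ which is a union of cells, there is $\lambda>1$ with the following property. If a low label in $Q$ is replaced by a high label, then $G_Q(y,x)$ is multiplied by at least $\lambda$, for all boundary sites $x,y$ of $Q$ and all values of the other labels.
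\end{lemma}

\begin{proof}
First let $Q=[0,15]\times[0,31]$ and $\eta=0$, and put $Q'=[2,6]\times[4,14]$. By (\ref{eq:weights}), all steps which enter $Q'$ from outside have weight zero, while all steps ending in $Q\setminus Q'$ have positive weight. The value $\alpha_{4,4}$ affects only steps ending in $Q'$. Thus $G_Q(y,x)$ does not depend on it.

All weights are non-decreasing in $\alpha_{10,10}$, and the weight of the step $(9,21)\to(10,21)$ is strictly increasing. The set $Q\setminus Q'$ is a union of four overlapping rectangles with at least two rows each, so it contains a path from $y$ to $x$ which uses this step. Hence $G_Q(y,x)$ increases strictly when a low label is replaced by a high one. By continuity and compactness, this remains true for some $\eta>0$, simultaneously for all $\theta\in\Theta$ and all low and high labels.

Now let $Q$ be a union of cells. Cutting paths at the steps between different cells, we write $G_Q(y,x)$ as a sum of products. Each factor is either a non-random weight or a sum over paths inside one cell between two of its boundary sites. When a low label is replaced by a high one, no product decreases. At least one increases strictly, because some path visits the cell in question. Compactness gives $\lambda>1$.
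\end{proof}

We fix this $\eta$. From now on $c$ and $C$ denote positive constants which depend only on $\mu$. There is $c_0\in(0,1)$ such that all steps have weight at least $c_0$, for all $\theta\in\Theta$.

\section{The Critical Coupling}\label{sec:critical}

\subsection{The Choice of $\theta$}

Let $n\in16\N$ and $y_1\in16\Z$. For $x$ in column $y_1+n$, let $Y_n(y,x)$ be the total weight of the paths from $y$ to $x$ which, except for their last site, stay in the columns $y_1,\dots,y_1+n-1$. Define the partition functions
\[
Y_n(y)=\sum_xY_n(y,x),\qquad Y_n=Y_n(0).
\]
They depend only on the labels of the cells in these columns. Lemma~\ref{lem:paths} and a path along an odd row show that
\begin{equation}\label{eq:apriori}
e^{-Cn}\le Y_n(y)\le C_1e^{\kappa n}.
\end{equation}
If $y'\in16\Z\times32\Z$, then $Y_n(y')$ has the distribution of $Y_n$. Every $y$ is within $32$ vertical steps of such a site $y'$. With $c_1=c_0^{32}$ we get
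\begin{equation}\label{eq:harnack}
c_1Y_n(y')\le Y_n(y)\le c_1^{-1}Y_n(y').
\end{equation}
Concatenating paths gives
\begin{equation}\label{eq:concat}
Y_{n'+n}\ge\sum_xY_{n'}(0,x)\,Y_n(x).
\end{equation}

Let $F_n(\theta)=\E\log Y_n+\log c_1$, a continuous function of $\theta$. We apply Jensen's inequality in (\ref{eq:concat}) with the weights $Y_{n'}(0,x)/Y_{n'}$, which are independent of the $Y_n(x)$. Together with (\ref{eq:harnack}) this gives $F_{n'+n}\ge F_{n'}+F_n$. Hence $F_n(\theta)\to\infty$ for all $\theta$ in the relatively open set
\[
S=\{\theta\in\Theta:F_n(\theta)>0\text{ for some }n\in16\N\}.
\]

For $\theta=4/3$, all horizontal steps in row $21$ have weight at least $4$. So $Y_n\ge c_0^{21}4^n$ and $4/3\in S$. For $\theta=\delta/2$, all steps have weight at most $\delta$. So $Y_n<1$ and $\delta/2\notin S$. We choose
\[
\theta_*=\inf S .
\]
Then $\theta_*\notin S$, that is,
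\begin{equation}\label{eq:nogrowth}
\E\log Y_n\le-\log c_1\qquad\text{for }\theta=\theta_*\text{ and all }n\in16\N.
\end{equation}

\subsection{Absence of Decay}

Since $\theta_*$ is a limit of points of $S$, there is also a bound in the opposite direction.

\begin{lemma}\label{lem:nodecay}
For $\theta=\theta_*$ and all $n\in16\N$ we have $\PP(Y_n\ge c)\ge cn^{-3}$.
\end{lemma}

\begin{proof}
It suffices to prove this for $\theta\in S$, with $c$ independent of $\theta$. The claim then follows from Fatou's lemma, as $Y_n$ is continuous in $\theta$.

Let $k\in\N$ and $K=2kn$. For a path counted in $Y_{Kn}$, let $x^j$ be its first site in column $jn$, and let $y^j$ be its last site in that column before $x^{j+1}$. By (\ref{eq:paths}),
\begin{equation}\label{eq:decomp}
Y_{Kn}\le\sum\ \prod_{j=0}^{K-1}C_1e^{-|x^j-y^j|}\,Y_n(y^j,x^{j+1}),
\end{equation}
where $x^0=0$ and the sum runs over all choices of the other $x^j$, $y^j$ in their columns. The sum of $e^{-|x-y|/2}$ over all $y$ in the column of $x$ is at most $5$, and $\sum_xe^{|y-x|/2}Y_n(y,x)\le C_1e^{\kappa n}$. So the terms of (\ref{eq:decomp}) with
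\[
\sum_j\big(|x^j-y^j|+|y^j-x^{j+1}|\big)>C_2Kn
\]
contribute at most $e^{-C_2Kn/2}(5C_1^2e^{\kappa n})^K$. This is less than $1/2$ for a large integer $C_2$.

Call $y$ \emph{open} if $Y_n(y)\ge c_2$, where $c_2<1$. The terms in which at most $k$ of the $y^j$ are open contribute at most
\[
2^K(5C_1)^Kc_2^{K-k}(C_1e^{\kappa n})^k\le\big(10C_1(c_2C_1e^\kappa)^{1/2}\big)^K .
\]
This is less than $1/2$ for a small constant $c_2$.

Thus, if $Y_{Kn}\ge1$, there are $k$ open sites in distinct columns among $0,n,\dots,(K-1)n$, whose rows, starting from row $0$, have total variation at most $2C_2n^2k$. The number of such sequences of sites is at most
\[
\binom{2kn}{k}\,2^k\binom{2C_2n^2k+k}{k}\le(C_3n^3)^k .
\]
Sites in distinct columns $jn$ are open independently. Suppose that $\PP(y\text{ is open})\le(2C_3n^3)^{-1}$ for all $y$. Then $\PP(Y_{Kn}\ge1)\le2^{-k}$, and (\ref{eq:apriori}) gives $F_{Kn}(\theta)\le CKn2^{-k}\to0$ as $k\to\infty$. This contradicts $\theta\in S$. So some $y$ is open with probability at least $(2C_3n^3)^{-1}$, and (\ref{eq:harnack}) completes the proof.
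\end{proof}

For the rest of the paper $\theta=\theta_*$.

\section{Large Values of the Partition Function}\label{sec:large}

Our goal in this section is to show that, with probability at least a negative power of $n$, the partition function $Y_n$ is larger than any power of $n$. We do this by raising labels in a region which the paths have to cross. A ball around a point of the path would not be enough, as the gain and the cost would both be powers of $n$. We use thin tubes instead.

\subsection{A Preliminary Result}

\begin{lemma}\label{lem:tubes}
Let $b\ge4$ be an integer, $K=4b^2$ and $\ell=b^K$. There is a family $\mathcal F$ of at most $\ell^8$ finitely supported functions $\xi:\Z^2\to[0,1]$, each with $\sum\xi^2\le CK$, which has the following property.

Let $\zeta(0)=0,\zeta(1),\dots,\zeta(\ell)$ be a nearest neighbor walk in $\Z^2$. Let $\mathcal G\subset[0,\ell)$ contain at least half of the points of every integer interval in $[0,\ell)$ with at least $\sqrt\ell$ points. Then some $\xi\in\mathcal F$ satisfies
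\[
\sum_{s\in\mathcal G}\xi(\zeta(s))\ge b^{5/2}/4 .
\]
\end{lemma}

\begin{proof}
In this proof we use the Euclidean norm $\|\cdot\|$ and write $\ell_k=b^k$. For $I=[s,s+\ell_k)$ let $v(I)=(\zeta(s+\ell_k)-\zeta(s))/\ell_k$, so that $\|v(I)\|\le1$. Start with $I_K=[0,\ell)$. Given $I_k$, split it into $b$ intervals $I'$ of length $\ell_{k-1}$, and let $I_{k-1}$ be one for which $\|v(I')\|$ is largest. Since $v(I_k)$ is the mean of the $v(I')$,
\[
\Delta_k^2:=\frac1b\sum_{I'}\|v(I')-v(I_k)\|^2\le\|v(I_{k-1})\|^2-\|v(I_k)\|^2 .
\]
Hence $\sum_k\Delta_k^2\le1$. Call $k$ \emph{straight} if $K/2<k\le K$ and $\Delta_k\le1/b$. At least $b^2$ indices are straight.

For $K/2<k\le K$, let $p_k$ and $p_k'$ be points of $\ell_{k-1}\Z^2$ nearest to the positions of $\zeta$ at the two ends of $I_k$. Let $T_k$ be the set of lattice points within distance $3\ell_{k-1}$ of the segment $[p_k,p_k']$. It has at most $C\ell_k^2/b$ elements.

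If $k$ is straight, then $\zeta(I_k)\subset T_k$. Indeed, at the ends of the intervals $I'$ the walk is within distance
\[
\ell_{k-1}\sum_{I'}\|v(I')-v(I_k)\|\le\ell_{k-1}b\Delta_k\le\ell_{k-1}
\]
of its chord over $I_k$. Passing to intermediate times, and rounding the ends of the chord, each add at most $\ell_{k-1}$. We set
\[
\xi=\max_{k\text{ straight}}\frac{\sqrt b}{\ell_k}\,\chi_{T_k}.
\]
Then $0\le\xi\le1$ and $\sum\xi^2\le CK$. For straight $k$, the set $I_k\setminus I_{k-1}$ contains at least $\ell_k/2-\ell_k/b\ge\ell_k/4$ points of $\mathcal G$. These sets are disjoint, so $\sum_{s\in\mathcal G}\xi(\zeta(s))\ge b^2\sqrt b/4$.

Let $\mathcal F$ consist of all functions which arise in this way. Each is determined by the set of straight indices and by the $K$ points $p_k,p_k'$. The points $p_K,p_K'$ lie within $2\ell_K$ of $0$, and for $k<K$ the points $p_k,p_k'$ lie within $2\ell_{k+1}$ of $p_{k+1}$. So there are at most $(4b^2+1)^2\le b^7$ choices for each of them, and $|\mathcal F|\le2^Kb^{7K}\le\ell^8$.
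\end{proof}

\subsection{A Change of Measure}

\begin{proposition}\label{prop:gain}
For every sufficiently large integer $b$, and $\ell=b^{4b^2}$, there is $n\in16\N$ with $n\le C\ell$ such that
\[
\PP\big(Y_n\ge\exp(cb^{5/2})\big)\ge\ell^{-24}.
\]
\end{proposition}

\begin{proof}
Choose an integer $M$ with $(1-p_-)^{M^2}\le2^{-8}$. We group the cells into \emph{blocks} of $M\times M$ cells, and identify the set of blocks with $\Z^2$, the block $0$ having its lower left corner at the origin. A block is \emph{usable} if it contains a low label. Let $\lambda>1$ be the constant of Lemma~\ref{lem:monotone} for a block, and let $n=16M(\ell+1)$.

The \emph{skeleton} $\mathfrak s$ of a path counted in $Y_n$ is the sequence of its steps between different blocks. We have $Y_n=\sum_{\mathfrak s}W_\omega(\mathfrak s)$, where $W_\omega(\mathfrak s)$ is a product of non-random weights and of one factor $G_Q(y,x)$ for each visit to a block $Q$. Here $x$ and $y$ are boundary sites of $Q$. The visited blocks form a nearest neighbor walk from block $0$ to a block with first coordinate $\ell$. We erase its loops and call the first $\ell$ steps of the resulting self-avoiding walk $\zeta_{\mathfrak s}$.

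Let $\Omega_1$ be the event that, for every self-avoiding walk of $r\ge\sqrt\ell$ blocks which starts within distance $\ell$ of $0$, at least half of its blocks are usable. Then
\[
\PP(\Omega_1^c)\le(2\ell+1)^2\sum_{r\ge\sqrt\ell}4^r\,2^r\,2^{-4r}.
\]
By Lemma~\ref{lem:nodecay}, the event $\Omega_1\cap\{Y_n\ge c\}$ therefore has probability at least $c\ell^{-3}$ for large $b$. On this event Lemma~\ref{lem:tubes} applies to each $\zeta_{\mathfrak s}$, with $\mathcal G$ the set of times at which it is in a usable block. Put $J_0=b^{5/2}/4$. Using the pigeonhole principle first for the skeletons and then for $\omega$, we find a non-random $\xi\in\mathcal F$ and an event $\Omega_2$ with $\PP(\Omega_2)\ge c\ell^{-11}$, on which the set
\[
\mathfrak S(\omega)=\Big\{\mathfrak s:\sum_{Q\text{ usable, on }\zeta_{\mathfrak s}}\xi(Q)\ge J_0\Big\}
\]
has total weight at least $c\ell^{-8}$.

We now define new labels $\omega'$. Independently for all cells, a low label in the block $Q$ is replaced, with probability $\xi(Q)$, by a sample from $\mu$ conditioned on $[s_+,1]$. All other labels are kept. Let $X_{\mathfrak s}$ be the number of blocks on $\zeta_{\mathfrak s}$ in which a label is replaced. By Lemma~\ref{lem:monotone},
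\[
W_{\omega'}(\mathfrak s)\ge\lambda^{X_{\mathfrak s}}W_\omega(\mathfrak s).
\]
Given $\omega\in\Omega_2$ and $\mathfrak s\in\mathfrak S(\omega)$, the variable $X_{\mathfrak s}$ is a sum of independent indicators with mean at least $J_0$. By Chebyshev's inequality, $X_{\mathfrak s}<J_0/2$ has conditional probability at most $4/J_0\le1/4$. By Markov's inequality, with conditional probability at least $1/2$ the skeletons with $X_{\mathfrak s}\ge J_0/2$ carry at least half of the $W_\omega$-weight of $\mathfrak S(\omega)$. In that case, since $\log\ell=4b^2\log b$ and $b$ is large,
\[
Y_n(\omega')\ge c\ell^{-8}\lambda^{J_0/2}\ge\exp(cb^{5/2}).
\]
Thus the event $\mathcal E=\{Y_n\ge\exp(cb^{5/2})\}$ satisfies $\PP'(\mathcal E)\ge c\ell^{-11}$, where $\PP'$ is the distribution of $\omega'$.

The measure $\PP'$ is a product measure. For a cell in the block $Q$, its density with respect to $\mu$ is $1-\xi(Q)$ on low labels, $1+\xi(Q)p_-/p_+$ on high labels, and $1$ otherwise. This density has second moment at most $1+C\xi(Q)^2$. Hence
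\[
\E\big((d\PP'/d\PP)^2\big)\le e^{CK}\le\ell
\]
for large $b$. The Cauchy-Schwarz inequality gives $\PP(\mathcal E)\ge\PP'(\mathcal E)^2/\ell\ge\ell^{-24}$.
\end{proof}

\section{The Density of States}\label{sec:dos}

\subsection{Approximate Eigenfunctions}

A large value of $Y_n$ gives a solution which grows. For an approximate eigenfunction we need it to decay again afterwards. This is forced by (\ref{eq:nogrowth}).

\begin{proposition}\label{prop:modes}
There is $C_4$ such that the following holds. Let $n\in16\N$, let $T\ge\max(n,C_4)$ be an integer, let $J\ge C_4\log T$, and suppose that $\PP(Y_n\ge e^J)\ge1/T$. Then, with probability at least $T^{-5}$, there is $u\ne0$ supported in $[-T^8,T^8]^2$ with
\[
\|h_\omega u\|\le e^{-J/5}\|u\|.
\]
\end{proposition}

\begin{proof}
Let $k_0=T^6+1$ and $M_j=\log Y_{jn}$ for $1\le j\le k_0$. Let $G(x)$ be the total weight of all paths from $0$ to $x$ which stay in the non-negative columns. By (\ref{eq:paths}) and (\ref{eq:apriori}) there is a non-random integer $D\le CT^7$ with
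\begin{equation}\label{eq:tail}
\sum_{0\le x_1\le k_0n+1,\ |x_2|\ge D}G(x)\le\frac12\min_{j\le k_0}Y_{jn}.
\end{equation}
Let $x^j$ be the lowest maximizer of $Y_{jn}(0,x)$ among the sites with $x_1=jn$ and $|x_2|<D$. As $Y_{jn}(0,x)\le G(x)$, (\ref{eq:tail}) gives
\begin{equation}\label{eq:best}
G(x^j)\ge Y_{jn}(0,x^j)\ge Y_{jn}/(4D).
\end{equation}
We say that there is a \emph{peak} if $M_j\ge\max(M_a,M_{a'})+J/4$ for some $1\le a<j<a'\le k_0$.

\emph{Step 1: A peak has probability at least $T^{-5}$.} Call $j<k_0$ a \emph{success} if $Y_n(x^j)\ge c_1e^J$. The labels to the left of column $jn$ determine $x^j$ and the outcomes for all smaller indices. Given these labels, $j$ is a success with probability at least $1/T$, by (\ref{eq:harnack}). Divide $1,\dots,T^6$ into $T^4$ groups of $T^2$ consecutive indices. With probability at least $1-T^4e^{-T}$ every group contains a success.

If $a$ is a success, then (\ref{eq:concat}) and (\ref{eq:best}) give $M_{a+1}\ge M_a+J/2$, provided that $C_4$ is large. If there is no peak, it follows that
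\[
M_{a'}\ge M_{a+1}-J/4\ge M_a+J/4\qquad\text{for all }a'>a.
\]
Suppose that there is no peak and that every group contains a success. At the first success $a$ we have $M_a\ge-CT^3$ by (\ref{eq:apriori}). Going from each success to the next, we get
\[
M_{k_0}\ge-CT^3+T^4J/4\ge T^4.
\]
In all cases $M_{k_0}\ge-CT^7$. If a peak had probability less than $T^{-5}$, we would obtain $\E M_{k_0}\ge T^4/2-CT^2$. For large $C_4$ this contradicts (\ref{eq:nogrowth}).

\emph{Step 2: A peak gives an approximate eigenfunction.} Let
\[
Q=\{x:an<x_1\le a'n,\ |x_2|\le D\},\qquad\varphi=G\chi_Q.
\]
We have $G=\mathcal TG$ in all positive columns. Hence only the steps between $Q$ and its complement contribute to $\varphi-\mathcal T\varphi$. The endpoints of these steps lie in the columns $an$, $an+1$, $a'n$, $a'n+1$, or else they occur in the sum (\ref{eq:tail}).

Let $i\in\{an,a'n\}$. Cutting paths at their first visit to column $i$ and using (\ref{eq:paths}), we see that the sum of $G$ over the columns $i$ and $i+1$ is at most $CY_i$. Therefore
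\[
\|\varphi-\mathcal T\varphi\|\le\|\varphi-\mathcal T\varphi\|_1\le C(Y_{an}+Y_{a'n})\le Ce^{-J/4}Y_{jn}\le CDe^{-J/4}\|\varphi\|,
\]
where the last inequality uses (\ref{eq:best}) and $x^j\in Q$. For large $C_4$, Lemma~\ref{lem:transfer} gives the required $u$.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:general}]
By Proposition~\ref{prop:gain}, for all large $b$ we may apply Proposition~\ref{prop:modes} with
\begin{equation}\label{eq:scales}
T=\ell^{24}=\exp(96\,b^2\log b),\qquad J=cb^{5/2}.
\end{equation}
Let $\varepsilon_b=2e^{-J/5}$, and let $P_\omega$ be the spectral projection of $h_\omega$ onto $(-\varepsilon_b,\varepsilon_b)$. The square $\Gamma=[-32T^8,32T^8)^2$ is a union of tiles. If $u$ is as in Proposition~\ref{prop:modes}, then $\|(I-P_\omega)u\|\le\|u\|/2$, and so
\[
\operatorname{tr}(\chi_\Gamma P_\omega\chi_\Gamma)\ge\frac{\langle u,P_\omega u\rangle}{\|u\|^2}\ge\frac34.
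\]
By stationarity,
\[
N(\varepsilon_b)-N(-\varepsilon_b)\ge\frac1{|\Gamma|}\,\E\operatorname{tr}(\chi_\Gamma P_\omega\chi_\Gamma)\ge cT^{-21}\ge\exp(-Cb^2\log b).
\]
Given a small $\varepsilon$, take the least $b$ with $\varepsilon_b\le\varepsilon$. Then $b\le C|\log\varepsilon|^{2/5}$, and (\ref{eq:main}) follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wegner}]
(a) With $T$, $J$ and $\Gamma$ as above, $h^\Gamma_\omega$ has an eigenvalue of modulus at most $e^{-J/5}$ with probability at least $T^{-5}$. The estimate in (a) would therefore give $J\le C'\log T$ with $C'$ independent of $b$. This contradicts (\ref{eq:scales}).

(b) Let $g_m=\langle\delta_m,(h_\omega-i\varepsilon)^{-1}\delta_m\rangle$, so that $|g_m|\le1/\varepsilon$. Then
\[
N(\varepsilon)-N(-\varepsilon)\le2\varepsilon\max_{m\in\Lambda}\E\operatorname{Im}g_m\le2\varepsilon^\tau\max_{m\in\Lambda}\E|g_m|^\tau,
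\]
and the claim follows from (\ref{eq:main}).
\end{proof}

\section{Concluding Remarks}\label{sec:remarks}

(i) We do not expect (\ref{eq:main}) to be sharp. The exponent $4/5$ comes from Lemma~\ref{lem:tubes}, which uses nothing about the paths except their length. Kardar-Parisi-Zhang scaling suggests that a fluctuation of $\log Y_n$ of size $J$ occurs once in a region of length $J^3$ and width $J^2$. This leads to the following two-dimensional version of the $1/\log^2$-law.

\begin{conjecture}
For the operators constructed here, $N(\varepsilon)-N(-\varepsilon)=|\log\varepsilon|^{-5+o(1)}$ as $\varepsilon\to0$.
\end{conjecture}

Proposition~\ref{prop:modes} reduces a lower bound by some power of $|\log\varepsilon|$ to a question about the polymer alone. It would suffice to show that $\PP(\log Y_n\ge n^c)\ge n^{-C}$ for all large $n\in16\N$.

(ii) Our examples are special by design. The coupling $\theta_*$ is tuned to a critical value, and we expect that a generic perturbation of $V_{per}$ destroys both the identity (\ref{eq:congruence}) and the singularity. What the examples show is that a proof of H\"older continuity in $d=2$ has to use more than independence and regularity of the distribution. They do not rule out the weak Wegner estimates, for exponentially small intervals, which suffice for multiscale analysis.

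(iii) We do not know whether the periodic background can be removed, or whether $q$ can be taken reflection symmetric as in \cite{NS}. Potentials of the form $V[w]$ without background are easy to write down, by perturbing $w(m)=m_1$. However, the sums over paths then diverge in the regions where the potential vanishes.

(iv) We have found no analogue of Theorem~\ref{thm:symmetry} for $d\ge3$, where the corresponding ansatz gives more equations than unknowns. It remains open whether, in those dimensions, the IDS is H\"older continuous for every bounded potential which is i.i.d.\ from cell to cell.

(v) If the increments of $w$ are periodic with even periods, then (\ref{eq:congruence}) shows that the Floquet determinant of $h_0+V[w]$ at energy zero factors as $\pm\det L(k)\det L(-k)$. This may be compared with the irreducibility theorem for coprime periods in \cite{Liu} and with the reducible Fermi curve found in \cite{BFL}.

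\begin{thebibliography}{99}

\bibitem{AM} M.~Aizenman and S.~Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. \textbf{157} (1993).

\bibitem{BLS} J.~Baker, M.~Loss and G.~Stolz, \emph{Low energy properties of the random displacement model}, J. Funct. Anal. \textbf{256} (2009).

\bibitem{BFL} T.~Brysiewicz, M.~Faust and W.~Liu, \emph{A counterexample to Fermi isospectral rigidity for two dimensional discrete periodic Schr\"odinger operators}, arXiv:2603.11183.

\bibitem{Chatterjee} S.~Chatterjee, \emph{A general method for lower bounds on fluctuations of random variables}, Ann. Probab. \textbf{47} (2019).

\bibitem{CS} W.~Craig and B.~Simon, \emph{Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices}, Comm. Math. Phys. \textbf{90} (1983).

\bibitem{DS} J.~Ding and C.~Smart, \emph{Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice}, Invent. Math. \textbf{219} (2020).

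\bibitem{DKS} P.~Duarte, S.~Klein and M.~Santos, \emph{A random cocycle with non H\"older Lyapunov exponent}, arXiv:1811.02647.

\bibitem{Dyson} F.~Dyson, \emph{The dynamics of a disordered linear chain}, Phys. Rev. \textbf{92} (1953).

\bibitem{ES} A.~Elgart and S.~Sodin, \emph{The trimmed Anderson model at strong disorder: localisation and its breakup}, J. Spectr. Theory \textbf{7} (2017).

\bibitem{Gade} R.~Gade, \emph{Anderson localization for sublattice models}, Nuclear Phys. B \textbf{398} (1993).

\bibitem{GK} Z.~Gan and H.~Kr\"uger, \emph{Optimality of log H\"older continuity of the integrated density of states}, Math. Nachr. \textbf{284} (2011).

\bibitem{GhK} F.~Ghribi and F.~Klopp, \emph{Localization for the random displacement model at weak disorder}, arXiv:0904.2890.

\bibitem{Jones} P.~Jones, \emph{Rectifiable sets and the traveling salesman problem}, Invent. Math. \textbf{102} (1990).

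\bibitem{KLNS} F.~Klopp, M.~Loss, S.~Nakamura and G.~Stolz, \emph{Localization for the random displacement model}, Duke Math. J. \textbf{161} (2012).

\bibitem{KN} F.~Klopp and S.~Nakamura, \emph{Spectral extrema and Lifshitz tails for non monotonous alloy type models}, Comm. Math. Phys. \textbf{287} (2009).

\bibitem{KV1} M.~Kotowski and B.~Vir\'ag, \emph{Dyson's spike for random Schroedinger operators and Novikov-Shubin invariants of groups}, Comm. Math. Phys. \textbf{352} (2017).

\bibitem{KV2} M.~Kotowski and B.~Vir\'ag, \emph{Tracy-Widom fluctuations in 2D random Schr\"odinger operators}, Comm. Math. Phys. \textbf{370} (2019).

\bibitem{LLZ} L.~Li, S.~Liu and L.~Zhang, \emph{Localization near the edge for the lattice Anderson-Bernoulli model in general dimension}, arXiv:2609.30209.

\bibitem{LZ} L.~Li and L.~Zhang, \emph{Anderson-Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle}, Duke Math. J. \textbf{171} (2022).

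\bibitem{Liu} W.~Liu, \emph{Irreducibility of the Fermi variety for discrete periodic Schr\"odinger operators and embedded eigenvalues}, Geom. Funct. Anal. \textbf{32} (2022).

\bibitem{MDH} O.~Motrunich, K.~Damle and D.~Huse, \emph{Particle-hole symmetric localization in two dimensions}, Phys. Rev. B \textbf{65} (2002).

\bibitem{NP} C.~Newman and M.~Piza, \emph{Divergence of shape fluctuations in two dimensions}, Ann. Probab. \textbf{23} (1995).

\bibitem{NS} R.~Nichols and G.~Stolz, \emph{Spectral properties of the discrete random displacement model}, arXiv:1008.1266.

\bibitem{ND} S.~Novikov and I.~Dynnikov, \emph{Discrete spectral symmetries of low-dimensional differential operators and difference operators on regular lattices and two-dimensional manifolds}, Russian Math. Surveys \textbf{52} (1997).

\bibitem{Veselic} I.~Veseli\'c, \emph{Wegner estimate for discrete alloy-type models}, arXiv:1006.4995.

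\bibitem{Wegner} F.~Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B \textbf{44} (1981).

\end{thebibliography}

\end{document}
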